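\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hau}{\mathcal{H}}
\newcommand{\gr}{\mathrm{Gr}_k(\R^n)}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sh}{\mathsf{t}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Endpoint Michael--Simon and the necessity of (AC1)]{The endpoint Michael--Simon inequality for anisotropic energies close to the area, and the necessity of (AC1)}
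\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F:\gr\to(0,\infty)$ be an anisotropic integrand, with $2\le k<n$. When $F$ is close to $1$ in $C^1$, we prove the Michael--Simon inequality with the optimal exponent: the $L^{k/(k-1)}$ norm of the density of a rectifiable varifold is bounded by its total first variation. The proof is a stopping-time argument based on classical results of Allard.

The usual Michael--Simon inequality is known to hold under the rank condition (AC1). We show that the endpoint bound can fail under (AC1) alone, even in weak form. We also prove that, outside a closed nowhere dense set of integrands, (AC1) is necessary for the usual inequality. Finally, we give an elliptic integrand for which the inequality fails on smooth embedded submanifolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and main results}
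The mass of a minimal $k$-dimensional submanifold in a ball of radius $r$, divided by $r^k$, is nondecreasing in $r$. Much of the theory of varifolds rests on this fact, which has no counterpart~\cite{All74} for the anisotropic energies
\[\mathcal{F}(\Sigma):=\int_\Sigma F(T_x\Sigma)\,d\hau^k(x).\]
Here and below $2\le k<n$, and an \emph{integrand} is a $C^1$ function $F:\gr\to(0,\infty)$. The main substitute for monotonicity is the Michael--Simon inequality, proved for the area in~\cite{All72,MS}. De Philippis and Pigati~\cite[Question 1.1]{DP} asked for its range of validity.

\begin{question}\label{q}
For which $F$ is there a constant $C$ such that
\begin{equation}\label{ms}
|V|(\R^n)^{k-1}\le\frac{C}{\theta_0}\,|\delta^FV|(\R^n)^k
\end{equation}
for all rectifiable $k$-varifolds $V$ with finite mass, finite first variation, and density $\theta\ge\theta_0>0$ at $|V|$-a.e.\ point?
\end{question}

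Building on unpublished work of Almgren, they proved~\cite[Theorem 1.3]{DP} that
\begin{equation}\label{ms.support}
|V|(\R^n)\le C\,\hau^k(\{\theta>0\})^{1/k}\,|\delta^FV|(\R^n),
\end{equation}
which implies~\eqref{ms}, when $k=2$, $n=3$ and $F$ is close to $1$ in $C^1$. Firester and Tsiamis extended the inequality to surfaces in any codimension~\cite{FT1}. Using the work of Gennaioli and Rindler~\cite{GR}, they then treated all dimensions, for a class containing the integrands close to the area and the convex ones in codimension one~\cite{FT2}.

The best result so far is due to De Philippis, Gennaioli, Pigati and Rindler. It assumes condition (AC1) from~\cite{DDG}: every average of the stress matrices of $F$ has rank at least $k$ (see Section~\ref{sec.prelim}). Under (AC1), they prove~\eqref{ms}~\cite[Theorem 1.6]{DGPR} and bound $\theta$ in $L^{p,\infty}(\hau^k)$ for some $p>1$~\cite[Theorem 1.4]{DGPR}. They leave open whether one can reach the endpoint $p=k/(k-1)$~\cite[Remark 1.5]{DGPR}.

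Our first result reaches the endpoint, in strong form, for integrands close to the area. It applies to all varifolds and controls the \emph{maximal density}
\[M_V(x):=\sup_{r>0}\frac{|V|(B_r(x))}{r^k}.\]

\begin{theorem}\label{main}
There exist $\eps,C>0$, depending only on $n$ and $k$, with the following property. If $\|F-1\|_{C^1}\le\eps$, then every $k$-varifold $V$ in $\R^n$ with finite mass and first variation satisfies
\begin{equation}\label{endpoint.max}
\int_{\R^n}M_V^{1/(k-1)}\,d|V|\le C\,|\delta^FV|(\R^n)^{k/(k-1)}.
\end{equation}
In particular, if $V$ is rectifiable with density $\theta$, then
\begin{equation}\label{endpoint}
\|\theta\|_{L^{k/(k-1)}(\hau^k)}\le C\,|\delta^FV|(\R^n).
\end{equation}
\end{theorem}

By scaling, no other exponent is possible in~\eqref{endpoint}. H\"older's inequality gives $|V|(E)\le C\hau^k(E)^{1/k}|\delta^FV|(\R^n)$ for every Borel set $E$, and~\eqref{ms.support} is the case $E=\{\theta>0\}$. For the area, a weak-type version of~\eqref{endpoint.max} is due to Menne and Scharrer~\cite{MeS}. For a special class of integrands in $\R^3$, a determinant estimate of endpoint type appears in the proof of~\cite[Theorem 1.5]{DP}.

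One cannot replace closeness to the area by (AC1). In fact no exponent works for the whole class, so the general form of the question in~\cite{DGPR} has a negative answer.

\begin{theorem}\label{no.exponent}
For every $p>1$ there exist a smooth integrand $F$ satisfying (AC1) and a compactly supported rectifiable $k$-varifold, with finite mass and first variation and with $\theta\ge1$ a.e., such that $\theta\notin L^{p,\infty}(\hau^k)$.
\end{theorem}

We now return to Question~\ref{q}. Let $\mathcal{A}$ be the set of integrands satisfying (AC1), which is open in the $C^1$ topology. If $F\notin\mathcal{A}$, there are stationary varifolds carried by a $(k-1)$-plane. These are not rectifiable, so they do not contradict~\eqref{ms}. We show that polyhedral counterexamples exist after a small change of $F$.

\begin{theorem}\label{necessity}
There is a $C^1$-open set $\mathcal{O}$ of integrands, whose closure is the complement of $\mathcal{A}$, such that the following hold for every $F\in\mathcal{O}$.
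\begin{itemize}
\item[(i)] There is a nonzero $F$-stationary polyhedral $k$-varifold which is periodic along a $(k-1)$-plane and lies at bounded distance from it.
\item[(ii)] Inequality~\eqref{ms} fails, even for integral polyhedral varifolds and $\theta_0=1$.
\end{itemize}
\end{theorem}

The set $\mathcal{A}\cup\mathcal{O}$ is open and dense, and~\eqref{ms} holds on $\mathcal{A}$ by~\cite[Theorem 1.6]{DGPR}. We obtain the following answer to Question~\ref{q}.

\begin{corollary}\label{answer}
Inequality~\eqref{ms} holds for all integrands in some $C^1$ neighborhood of $F$ if and only if $F$ satisfies (AC1). Outside a closed nowhere dense set of integrands, \eqref{ms} is equivalent to (AC1).
\end{corollary}

The perturbations used for Theorem~\ref{necessity} need not preserve ellipticity. On the other hand, Jakimiuk, Kolasi\'nski and Le\'sniak~\cite{JKL} showed that (AC1) can fail for integrands induced by a scalar product on $\Lambda_k\R^n$. Such integrands are analytic and elliptic~\cite[5.1.2]{Federer}. We show that~\eqref{ms} itself can fail in this class.

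\begin{theorem}\label{elliptic}
If $n\ge k+5$, there is an integrand $F$, induced by a scalar product on $\Lambda_k\R^n$, which admits a properly embedded analytic stationary submanifold $\Sigma\cong\mathbb{S}^1\times\R^{k-1}$ at bounded distance from a $(k-1)$-plane. Inequality~\eqref{ms} fails for compact pieces of $\Sigma$ with multiplicity one.
\end{theorem}

\subsection{A stopping-time argument for density ratios}
The proof of Theorem~\ref{main} does not use the Kakeya-type bounds of~\cite{DP} or the heat flow of~\cite{GR,DGPR}. In a cube where the first variation is small, $V$ is close to a varifold which is stationary for the area. At almost every point, the latter has either zero density or a tangent plane. In the first case the density ratio of $V$ drops by a large factor at a smaller scale, and we start again from there. In the second case Allard's strong constancy lemma bounds the density ratios of $V$ at \emph{all} smaller scales, outside a set of small mass. This gives a contraction which can be iterated, in the spirit of Caffarelli and Peral~\cite{CP}. The cubes where the first variation is large are summed with a Hardy-type inequality.

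\subsection{Polyhedral varifolds for general integrands}
For Theorem~\ref{necessity}, we allow each face of a polyhedral complex to carry any stress close to the one prescribed by $F$. We prove that a single face can then absorb every small system of forces with zero resultant, at a cost which grows only polynomially with the distance. Hence an exponentially decaying equilibrium can be truncated. The integrand is chosen at the end, to fit the stresses.

Choosing the integrand after the solution is familiar from convex integration; see~\cite{HT} for the anisotropic setting. Polyhedral chains with prescribed tangent planes are built in~\cite{DLY}, and polyhedral varifolds are viewed as chains with multivector coefficients in~\cite{White}.

Two questions remain open. We do not decide~\eqref{ms} for every integrand in the exceptional set of Corollary~\ref{answer}. We also do not know whether~\eqref{endpoint} holds for all convex integrands in codimension one.

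\section{Preliminaries}\label{sec.prelim}
We identify a plane $P\in\gr$ with the orthogonal projection $\pi_P$ onto it. For a vector $v$ and a linear form $\varphi$, we write $v\otimes\varphi$ for the map $u\mapsto\varphi(u)v$. By~\cite[Lemma A.2]{DDG}, the first variation of a $k$-varifold $V$ is
\[\langle\delta^FV,X\rangle=\int\tr\big(T_F(P)\,dX(x)\big)\,dV(x,P),\]
where
\[T_F(P):=F(P)\pi_P+2\pi_P\nabla F(P)(I-\pi_P)\]
and $\nabla F(P)$ is the gradient of $F$ on $\gr$, a symmetric matrix. The \emph{stress} $T_F(P)$ is the transpose of the matrix $B_F(P)$ of~\cite{DDG,DP}. The map $(F(P),dF(P))\mapsto T_F(P)$ is a linear isomorphism onto the space
\[\cB(P):=\{B\in\R^{n\times n}:\operatorname{im}B\subseteq P,\ B|_P\in\R\cdot\mathrm{id}_P\},\]
of dimension $d:=k(n-k)+1$. In particular $\max_P|T_F(P)|$ is equivalent to the $C^1$ norm, and $\Pi_F(P):=T_F(P)/F(P)$ is a projection onto $P$, in general oblique.

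Condition (AC1) says that all matrices in the convex hull of $\{T_F(P):P\in\gr\}$ have rank at least $k$. It is an open condition because this convex hull is compact.

We use two results of Allard. The first combines the monotonicity formula with the rectifiability theorem~\cite[5.1 and 5.5]{All72}.

\begin{theorem}\label{allard}
Let $V$ be a $k$-varifold in an open set $U$, stationary for the area. Then $r^{-k}|V|(B_r(x))$ is nondecreasing in $r$ as long as $B_r(x)\subseteq U$. For $|V|$-a.e.\ $x$, either this ratio tends to $0$ as $r\to0$, or the dilations of $V$ around $x$ converge as varifolds to $\theta P$, for some $\theta>0$ and $P\in\gr$.
\end{theorem}

The second is the strong constancy lemma~\cite{All86}, in the form of~\cite[Lemma 3.2]{DDG}.

\begin{lemma}\label{constancy}
Let $F_i\to1$ in $C^1$ and let $W_i$ be $k$-varifolds supported in a fixed ball, with $|W_i|(\R^n)$ and $|\delta^{F_i}W_i|(\R^n)$ bounded. Assume that $\int|S-P|\,dW_i(x,S)\to0$ for some $P\in\gr$. Then a subsequence of $(\pi_P)_*|W_i|$ converges in total variation to a function in $L^1(P)$.
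\end{lemma}

Finally, the stress can be prescribed at finitely many planes.

\begin{lemma}\label{jets}
Let $F$ be an integrand, let $P_1,\dots,P_N$ be distinct planes, let $\Pi_i$ be a projection onto $P_i$, and let $\rho>0$. There is an integrand $G$, smooth if $F$ is smooth, with $T_G(P_i)=F(P_i)\Pi_i$ and the following property. For every $P$, either $T_G(P)=T_F(P)$, or there are $i$ and $s\in[-1,1]$ such that
\[|P-P_i|<\rho,\qquad\big|T_G(P)-T_F(P)-sF(P_i)(\Pi_i-\Pi_F(P_i))\big|<\rho.\]
\end{lemma}

\begin{proof}
Choose smooth functions $h_i$ with $h_i(P_i)=0$ and $T_{h_i}(P_i)=F(P_i)(\Pi_i-\Pi_F(P_i))$. Take cut-offs $0\le\chi_i\le1$, equal to $1$ near $P_i$ and with small disjoint supports. Then $G:=F+\sum_it\chi_i\sin(h_i/t)$ works for $t>0$ small, since $G-F=O(t)$ and $d(G-F)=\sum_i\chi_i\cos(h_i/t)\,dh_i+O(t)$.
\end{proof}

\section{Dyadic inequalities for varifolds}\label{sec.dyadic}
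In this section and the next, $V$ is a $k$-varifold with finite mass and first variation, and
\[\mu:=|V|,\qquad\nu:=|\delta^FV|,\qquad q:=\frac1{k-1}.\]
All constants depend only on $n$ and $k$. Dyadic cubes are half-open. We write $\ell(Q)$ for the side of $Q$, and $tQ$ for the open concentric cube of side $t\ell(Q)$. Set
\[D(Q):=\frac{\mu(3Q)}{\ell(Q)^k},\qquad a(Q):=\frac{\mu(3Q)}{\ell(Q)}.\]
Since $kq=1+q$, we have
\begin{equation}\label{aD}
a(Q)^{1+q}=D(Q)^q\mu(3Q).
\end{equation}

\subsection{Cubes with small first variation}

\begin{proposition}\label{stopping}
There exist $C_0\ge1$ and $\eps_0>0$ such that the following holds. If $\|F-1\|_{C^1}\le\eps_0$ and $\nu(3Q)\le\eps_0a(Q)$, then there is a family $\cS(Q)$ of disjoint dyadic cubes, strictly contained in $Q$, such that
\begin{itemize}
\item[(i)] $\sum_{R\in\cS(Q)}a(R)^{1+q}\le\frac12a(Q)^{1+q}$;
\item[(ii)] $D(R)\le C_0D(Q)$ for every dyadic $R\subseteq Q$ not contained in a member of $\cS(Q)$.
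\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1.} The case $\mu(3Q)=0$ is trivial. Otherwise we rescale space and multiplicity so that $Q=[0,1)^n$ and $\mu(3Q)=1$. The constant $C_0$ is specified in Step 4. If no $\eps_0$ works, there are counterexamples $V_j,F_j$ with $F_j\to1$ in $C^1$, $\mu_j(3Q)=1$ and $\nu_j(3Q)\to0$.

We restrict $V_j$ to $3Q$. Along a subsequence, $V_j$ converges there to a varifold $V_\infty$, which is stationary for the area. By monotonicity, its weight satisfies $\mu_\infty(B_\rho(z))\le(2\rho)^k$ for $z\in\overline{2Q}$ and $\rho\le\frac12$. Using a finite net of centers and radii, we find $C_1$ such that, for every $r>0$ and all $j$ large depending on $r$,
\begin{equation}\label{large.radii}
\mu_j(B_\rho(z))\le C_1\rho^k\qquad\text{for all }z\in\overline{2Q},\ \rho\ge r.
\end{equation}
Set $C_2:=C_1+2^k+1$ and consider the closed sets
\[E_j:=\{z\in\overline{2Q}:\mu_j(B_\rho(z))\le C_2\rho^k\text{ for all }\rho>0\}.\]

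\emph{Step 2.} Call $x\in2Q$ \emph{flat} if the dilations of $V_\infty$ around $x$ converge to some $\theta P$ with $\theta>0$. Then $\theta\omega_k\le2^k$, where $\omega_k$ is the volume of the unit $k$-ball. We claim that, for flat $x$,
\begin{equation}\label{flat}
\lim_{r\to0}\ \limsup_{j\to\infty}\frac{\mu_j(B_r(x)\setminus E_j)}{\mu_\infty(B_r(x))}=0.
\end{equation}
Otherwise there are $r_i\to0$ and $j_i\to\infty$ along which the quotient is bounded away from zero. Let $W_i$ be $V_{j_i}$ dilated around $x$ by the factor $1/r_i$, with $x$ moved to the origin. Taking $j_i$ large, we can ensure that $W_i\rightharpoonup\theta P$, that the first variation of $W_i$ in $B_3$ tends to zero, and that~\eqref{large.radii} holds for $j=j_i$ and $r=r_i$.

Let $\psi\in C^1_c(B_3)$ satisfy $0\le\psi\le1$ and $\psi=1$ on $B_2$. Lemma~\ref{constancy} applies to $\psi W_i$. Along a subsequence we get
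\[(\pi_P)_*(\psi|W_i|)=\theta\psi\,\hau^k|_P+e_i,\qquad|e_i|(P)\to0.\]
Suppose that $z\in B_1$ corresponds to a point outside $E_{j_i}$. By~\eqref{large.radii}, there is $\rho<1$ with $|W_i|(B_\rho(z))>C_2\rho^k$. Projecting, we get $|e_i|(B_\rho(\pi_Pz))>\rho^k$. Thus $\pi_Pz$ belongs to
\[U_i:=\{y\in P:|e_i|(B_\rho(y))>\rho^k\text{ for some }\rho>0\}.\]
The Hardy--Littlewood inequality on $P$ gives $\hau^k(U_i)\le C|e_i|(P)$. Hence
\[|W_i|(B_1\cap\pi_P^{-1}(U_i))\le\theta\hau^k(U_i)+|e_i|(P)\to0.\]
Since $r_i^{-k}\mu_\infty(B_{r_i}(x))\to\theta\omega_k>0$, this is a contradiction.

\emph{Step 3.} Fix a small $\eta>0$. Given a dyadic number $\ell\le\frac14$, call a dyadic cube $R\subset Q$ of side $\ell$ \emph{thin} if $\mu_\infty(\overline{3R})<\eta\ell^k$, and \emph{thick} otherwise. Let $K_\ell\subset2Q$ be the union of the sets $\overline{3R}$ with $R$ thick.

A point of zero density lies outside $K_\ell$ for all small $\ell$. By Theorem~\ref{allard}, we can therefore fix $\ell$ so that the non-flat points of $K_\ell$ have $\mu_\infty$-measure less than $\eta$. By the Besicovitch covering theorem, there are finitely many disjoint open balls, on each of which the upper limit in~\eqref{flat} is less than $\eta$, covering $K_\ell$ up to a compact set of $\mu_\infty$-measure less than $2\eta$. It follows that, for $j$ large,
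\begin{equation}\label{small.bad}
\mu_j(K_\ell\setminus E_j)\le3\eta.
\end{equation}

\emph{Step 4.} Fix a large $j$, and compute $D$ and $a$ with $\mu_j$. Let $\cS(Q)$ consist of the thin cubes, together with the family $\cS'$ of the maximal dyadic cubes $R$ which are contained in a thick cube and satisfy $5R\cap E_j=\emptyset$.

By~\eqref{large.radii} and the definition of $E_j$, there is $C_0=C_0(n,k)\ge1$ such that $D(R)\le C_0$ for every dyadic $R\subseteq Q$ with $\ell(R)\ge\ell$ or $5R\cap E_j\ne\emptyset$. This proves (ii). Applying the same bound to $R$ or to its parent, we get $D(R)\le2^kC_0$ for $R\in\cS'$.

For $R\in\cS'$, the cubes $3R$ lie in $K_\ell\setminus E_j$ and have bounded overlap. Indeed, if $z\in3R$, then either $\ell(R)=\ell$ or $\ell(R)\le\dist(z,E_j)\le C\ell(R)$. The triples of the thin cubes also have bounded overlap, and $D(R)<\eta$ for $R$ thin and $j$ large. By~\eqref{aD} and~\eqref{small.bad},
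\[\sum_{R\in\cS(Q)}a(R)^{1+q}\le C\eta^q+CC_0^q\eta.\]
Since $C$ and $C_0$ do not depend on $\eta$, this is at most $\frac12$ for $\eta$ small. So $V_j$ is not a counterexample.
\end{proof}

\subsection{Cubes with large first variation}
We call a dyadic cube $Q$ \emph{loaded} if $\nu(3Q)>\eps_0a(Q)$.

\begin{proposition}\label{loaded}
If $\|F-1\|_{C^1}$ is small enough, then
\[\sum_{Q\text{ loaded}}a(Q)^{1+q}\le C\nu(\R^n)^{1+q}.\]
\end{proposition}

\begin{proof}
If $\nu=0$ there are no loaded cubes, so we can assume $\nu(\R^n)=1$. Let $\kappa(t):=\min\{t,t^{-1/2}\}$ and
\[\alpha(y,r):=\int\kappa\Big(\frac{|x-y|}{r}\Big)\,d\nu(x),\qquad b(y,r):=\nu(\overline B_{\sqrt n\,r}(y)).\]
Note that $\alpha(y,tr)\le t^{1/2}\alpha(y,r)$ for $t\ge1$.

\emph{Step 1.} We have
\begin{equation}\label{hardy}
\mu(B_r(y))\le Cr\alpha(y,r).
\end{equation}
To see this, take $y=0$ and test the first variation with $X(x):=(r^2+|x|^2)^{-3/4}x$. This is allowed because $X$ and $dX$ are bounded and $\mu,\nu$ are finite. Since $k\ge2$ and $T_F(P)$ is close to $\pi_P$,
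\[\tr(T_F\,dX)=(r^2+|x|^2)^{-3/4}\Big[\tr T_F-\frac32\,\frac{x\cdot T_Fx}{r^2+|x|^2}\Big]\ge\frac14(r^2+|x|^2)^{-3/4}.\]
As $|X(x)|\le r^{-1/2}\kappa(|x|/r)$, we obtain~\eqref{hardy}.

\emph{Step 2.} Define $H:=\min\{\alpha,b\}\,b^{q-1}$, with $H:=0$ where $b=0$. We claim that
\begin{equation}\label{scales}
\sum_{\ell\in2^\Z}H(y,\ell)\le C\qquad\text{for every }y.
\end{equation}
For $s\in\{1,\frac12,\frac14,\dots\}$, let $I_s$ be the set of $\ell\in2^\Z$ with $s/2<b(y,\ell)\le s$. If $I_s\neq\emptyset$, let $\rho:=\sqrt n\sup I_s\in(0,\infty]$. Then $\nu(\overline B_\rho(y))\le s$ and
\[\alpha(y,\ell)\le\int_{\overline B_\rho(y)}\kappa\Big(\frac{|x-y|}{\ell}\Big)\,d\nu(x)+\Big(\frac\ell\rho\Big)^{1/2}.\]
The sum $\sum_{\ell\in2^\Z}\kappa(t/\ell)$ is bounded uniformly in $t$. Hence
\[\sum_{\ell\in I_s}\min\{\alpha(y,\ell),s\}\le Cs+\sum_{\ell\in I_s}\min\{s,(\ell/\rho)^{1/2}\}\le Cs(1+|\log s|).\]
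Multiplying by $(s/2)^{q-1}$ and summing over $s$ gives~\eqref{scales}.

\emph{Step 3.} Let $Q$ be a loaded cube of side $\ell$. For a dyadic cube $Q'$ of the same side, let $w(Q,Q')$ be $1$ plus the distance between the centers divided by $\ell$. Fix $N:=k(n+2)$ and choose $Q'$ maximizing $\nu(Q')w(Q,Q')^{-N}$. Write $w:=w(Q,Q')$ and let $y\in Q'$. Comparing $Q'$ with the neighbors of $Q$, and then with its own neighbors, we get
\[a(Q)\le C\nu(3Q)\le Cw^{-N}\nu(Q'),\qquad\nu(Q')\le b(y,\ell)\le C\nu(Q').\]
Since $3Q\subset B_{Cw\ell}(y)$, inequality~\eqref{hardy} also gives $a(Q)\le Cw^{3/2}\alpha(y,\ell)$. Therefore
\[a(Q)^{1+q}\le Cw^{3/2-Nq}\min\{\alpha(y,\ell),b(y,\ell)\}\,\nu(Q')^q.\]
Averaging over $y\in Q'$ with respect to $\nu$, we arrive at
\[a(Q)^{1+q}\le Cw(Q,Q')^{3/2-Nq}\int_{Q'}H(y,\ell)\,d\nu(y).\]
For fixed $Q'$, the coefficients have bounded sum over $Q$, because $Nq-\frac32>n$. We sum over $Q'$ and $\ell$, and conclude by~\eqref{scales}.
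\end{proof}

\section{Proof of the endpoint inequality for anisotropies close to the area}
We now prove Theorem~\ref{main}. Take $\eps$ so small that Propositions~\ref{stopping} and~\ref{loaded} apply. The family $\cS(Q)$ has been defined when $Q$ is not loaded. When $Q$ is loaded, let $\cS(Q)$ consist of its $2^n$ children. Then property (ii) of Proposition~\ref{stopping} is trivial, and $\sum_{R\in\cS(Q)}a(R)^{1+q}\le Ca(Q)^{1+q}$.

Fix a dyadic number $\ell_0$. Let $\cG_0$ be the family of dyadic cubes of side $\ell_0$, and set
\[\cG_{i+1}:=\bigcup_{Q\in\cG_i}\cS(Q),\qquad\cG:=\bigcup_i\cG_i,\qquad s_i:=\sum_{Q\in\cG_i}a(Q)^{1+q}.\]
We have $s_0\le(3^n\mu(\R^n)/\ell_0)^{1+q}$ and
\[s_{i+1}\le\frac12s_i+C\sum_{Q\in\cG_i\text{ loaded}}a(Q)^{1+q}.\]
No cube belongs to two generations, so Proposition~\ref{loaded} yields
\[\sum_is_i\le2s_0+C\nu(\R^n)^{1+q}.\]

Given $x$ and $r\le\ell_0$, let $R\ni x$ be the dyadic cube with $r\le\ell(R)<2r$. Let $Q$ be the smallest cube of $\cG$ containing $R$. Since $B_r(x)\subseteq3R$, property (ii) gives
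\[r^{-k}\mu(B_r(x))\le2^kD(R)\le2^kC_0D(Q).\]
Using~\eqref{aD}, we deduce that
\[\int\sup_{r\le\ell_0}\Big(\frac{\mu(B_r(x))}{r^k}\Big)^q\,d\mu(x)\le C\sum_{Q\in\cG}D(Q)^q\mu(Q)\le Cs_0+C\nu(\R^n)^{1+q}.\]
Letting $\ell_0\to\infty$ proves~\eqref{endpoint.max}. If $V$ is rectifiable, then $\omega_k\theta\le M_V$ and $\int\theta^q\,d\mu=\int\theta^{1+q}\,d\hau^k$, which gives~\eqref{endpoint}.\qed

\section{Polyhedral stresses}\label{sec.poly}
In this section we fix an arbitrary integrand $F$ and $\eps>0$. The set
\[K(P):=\{t\Pi:t>0,\ \Pi\text{ is a projection onto }P,\ |\Pi-\Pi_F(P)|<\eps\}\]
is an open convex cone in $\cB(P)$.

A \emph{cell} is a compact convex polytope $\sigma$ of dimension $k$, and $P_\sigma\in\gr$ denotes its direction. For $B\in\cB(P_\sigma)$ we consider the functional
\[[\sigma,B](X):=\int_\sigma\tr(B\,dX)\,d\hau^k=\sum_e\int_e\eta_e\cdot BX\,d\hau^{k-1},\]
where $e$ ranges over the facets of $\sigma$ and $\eta_e$ is the outer conormal. Thus $[\sigma,T_F(P_\sigma)]$ is the first variation of $\sigma$.

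Given a $(k-1)$-dimensional polytope $e$ and a linear form $\varphi$ which is constant on $e$, the \emph{load} $(e,\varphi)$ is the functional sending $X$ to the average of $\varphi(X)$ on $e$. We use three sets of vector measures:
\begin{itemize}
\item $\cE$ is the linear span of the loads;
\item $\cD$ is the linear span of all the $[\sigma,B]$;
\item $\cP$ is the cone of finite sums of terms $[\sigma,B]$ with $B\in K(P_\sigma)$, including $0$.
\end{itemize}
We have $\cP\subset\cD\subset\cE$, since $B$ is scalar on $P_\sigma$. The \emph{resultant} of $f\in\cE$ is the linear form obtained by restricting $f$ to constant vector fields.

\subsection{Two identities}

\begin{lemma}\label{resultant}
An element of $\cE$ belongs to $\cD$ if and only if its resultant vanishes.
\end{lemma}

\begin{proof}
Elements of $\cD$ clearly vanish on constant fields. For the converse we work in $\cE/\cD$.

Let $\varphi\ne0$, and let $e,e'$ be two facets of a $k$-simplex $\sigma$ contained in a hyperplane $\{\varphi=c\}$. The vector $v$ joining the vertices opposite to $e$ and $e'$ is parallel to all the other facets. Hence $[\sigma,v\otimes\varphi]$ is a nonzero multiple of $(e,\varphi)-(e',\varphi)$. The hyperplane has dimension at least $k$, so any two $(k-1)$-simplices in it are connected by such moves: replace the vertices one at a time by generic points. Thus the class of $(e,\varphi)$ depends only on $\varphi$ and $c$. We denote it by $\langle\varphi,x\rangle$, where $x$ is any point with $\varphi(x)=c$, and set $\langle0,x\rangle:=0$.

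Two hyperplanes through $x$ contain a common $(k-1)$-simplex, so $\langle\varphi,x\rangle$ is linear in $\varphi$. The difference $\langle\varphi,x\rangle-\langle\varphi,0\rangle$ vanishes when $\varphi(x)=0$. For $x\neq0$ it therefore equals $\varphi(x)z_x$, for some $z_x\in\cE/\cD$. If $x,x'$ are linearly independent, a form with $\varphi(x)=\varphi(x')=1$ shows that $z_x=z_{x'}$. So $z_x=z$ does not depend on $x$.

It follows that the class of any $f\in\cE$ with zero resultant is $f(\mathrm{id})z$, where $\mathrm{id}(x)=x$. Taking $f=[\sigma,\pi_{P_\sigma}]$, for which $f(\mathrm{id})=k\hau^k(\sigma)\neq0$, we get $z=0$.
\end{proof}

The second identity expresses the fact that constant forms are null Lagrangians. Let $\omega$ be a constant $k$-form and $\tau$ an oriented cell, with unit $k$-vector $\vec\tau$. Define the matrix $B_\omega(\tau)$ by
\[\tr(B_\omega(\tau)L)=\frac{d}{dt}\Big|_{t=0}\omega\big((I+tL)_*\vec\tau\big)\qquad\text{for all }L\in\R^{n\times n}.\]
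It belongs to $\cB(P_\tau)$ and depends continuously on $\vec\tau$. If $\Pi$ is a projection onto $P_\tau$ and $\omega$ is the pullback by $\Pi$ of the volume form, then $B_\omega(\tau)=\Pi$. By linearity, every element of $\cB(P_\tau)$ has the form $B_\omega(\tau)$. Cartan's formula gives $[\tau,B_\omega(\tau)](X)=\int_{\partial\tau}\iota_X\omega$, and so
\begin{equation}\label{stokes}
\partial\sigma=\sum_ic_i\,\partial\tau_i\quad\Longrightarrow\quad[\sigma,B_\omega(\sigma)]=\sum_ic_i[\tau_i,B_\omega(\tau_i)].
\end{equation}

\subsection{Absorption of forces}

\begin{proposition}\label{absorb}
Let $p\in\cP\setminus\{0\}$. For every $f\in\cD$ there is $t>0$ with $tp\pm f\in\cP$.
\end{proposition}

\begin{proof}
Let $\cJ$ be the linear space of all $f\in\cD$ with this property. If $f,g\in\cP$ and $f+g\in\cJ$, then $f\in\cJ$. Call a cell $\sigma$ \emph{controlled} if $[\sigma,B]\in\cJ$ for some $B\in K(P_\sigma)$. In that case the same holds for every $B'\in\cB(P_\sigma)$, because $B/2\pm sB'\in K(P_\sigma)$ for small $s$.

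The cells appearing in $p$ are controlled. So is every cell contained in a controlled cell, and every cell which can be subdivided into controlled cells. We must show that all cells are controlled. We write $\Delta(x,P,r):=B_r(x)\cap(x+P)$, and call this disk controlled if all the cells in it are.

\emph{Step 1.} There is $c\in(0,1)$ such that, if $\Delta(x,P,r)$ is controlled, then so is $\Delta(x',P',cr)$ whenever $|x'-x|\le cr$ and $|P'-P|\le c$.

Indeed, by scaling we can take $x=0$ and $r=1$. Let $\sigma\subset\Delta(0,P,1)$ be a regular simplex of fixed size centered at $0$, with a fixed triangulation having $\frac12\sigma$ as one of its simplices. Write $x'+P'$ as the graph of an affine map $P\to P^\perp$. Let $u:\sigma\to P^\perp$ be the piecewise affine map which agrees with it at the vertices of $\frac12\sigma$ and vanishes at the other vertices. Then $u=0$ on $\partial\sigma$ and $|du|\le Cc$.

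Apply~\eqref{stokes} to the simplices $\tau_i$ of the graph of $u$, with $\omega$ the pullback of the volume form by $\Pi_F(P)$. By uniform continuity of $\Pi_F$, we have $B_\omega(\tau_i)\in K(P_{\tau_i})$ if $c$ is small, independently of $P$. Hence all the $\tau_i$ are controlled. For $c$ small, the one lying over $\frac12\sigma$ contains $\Delta(x',P',c)$.

\emph{Step 2.} The Grassmannian is compact and connected. A bounded number of applications of Step 1 therefore gives $c'>0$ such that, if $\Delta(x,P,r)$ is controlled, then every cell contained in $B_{c'r}(x)$ is controlled.

\emph{Step 3.} Let $U$ be the set of points having a neighborhood in which all cells are controlled. It is open, and nonempty by Step 2. By subdivision, all cells contained in $U$ are controlled.

If $U\ne\R^n$, there is a ball $B_R(z)\subseteq U$ with a boundary point $y\notin U$. Let $x$ be the point of the segment $[z,y]$ at distance $s<R$ from $y$. For any $k$-plane $P$ orthogonal to $y-z$, the disk $\Delta(x,P,\sqrt{Rs})$ lies in $B_R(z)$, so it is controlled. By Step 2, $U$ contains $B_{c'\sqrt{Rs}}(x)$. This ball contains $y$ when $s$ is small, a contradiction.
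\end{proof}

Thus each $p\in\cP\setminus\{0\}$ defines a seminorm on $\cD$,
\[\|f\|_p:=\inf\{t>0:tp\pm f\in\cP\}.\]
We denote by $\sh_x$ the translation of measures by $x\in\R^n$.

\begin{lemma}\label{growth}
Given $p\in\cP\setminus\{0\}$ and a lattice $\Lambda\subset\R^n$, there are $C,N$ such that $\|\sh_xf\|_p\le C(1+|x|)^N\|f\|_p$ for all $x\in\Lambda$ and $f\in\cD$.
\end{lemma}

\begin{proof}
A linear map $T:\cD\to\cD$ preserving $\cP$ satisfies $\|Tf\|_p\le\|Tp\|_p\|f\|_p$. This applies to translations, to the pushforward $\mathsf d$ under $x\mapsto2x$, and to $\mathsf d^{-1}$. We have $\sh_{2x}=\mathsf d\,\sh_x\mathsf d^{-1}$. By binary expansion, $\sh_x$ is then a product of $O(\log(2+|x|))$ factors, each equal to $\mathsf d^{\pm1}$ or to a translation by $\pm v$ with $v$ in a fixed basis of $\Lambda$.
\end{proof}

\subsection{Periodic equilibria}
The \emph{moment} of $f\in\cD$ is the matrix $m(f)$ such that $f$ takes the value $\tr(m(f)L)$ on each linear field $x\mapsto Lx$. Thus $m([\sigma,B])=\hau^k(\sigma)B$. If $f\in\cE$ has resultant $\varphi$, then $(\sh_v-1)f\in\cD$ by Lemma~\ref{resultant}, and
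\begin{equation}\label{moment}
m((\sh_v-1)f)=v\otimes\varphi.
\end{equation}

\begin{proposition}\label{tube}
Assume that $F$ does not satisfy (AC1). Then there are $g\in\cP\setminus\{0\}$, linearly independent vectors $v_1,\dots,v_{k-1}$ and $g_1,\dots,g_{k-1}\in\cE$ such that
\begin{equation}\label{periodic}
g=\sum_{i<k}(\sh_{v_i}-1)g_i.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $A$ be a convex combination of stresses $T_F(P)$ with rank less than $k$. Note that $\tr A>0$. Choose a basis $v_1,\dots,v_n$ of $\R^n$ whose first $k-1$ vectors span a space containing $\operatorname{im}A$, and let $\Lambda$ be the lattice it generates.

By~\eqref{moment}, the map $m:\cD\to\R^{n\times n}$ is onto. Since $A$ is the moment of a nonzero element of $\cP$, Proposition~\ref{absorb} shows that $A$ is an interior point of $m(\cP)$. The convex cone generated by the sets $K(P)$, with $P$ spanned by vectors of $\Lambda$, is dense in $m(\cP)$. Hence it contains the interior of $m(\cP)$. So $A=m(p)$, where $p\in\cP\setminus\{0\}$ is a sum of terms $[\sigma,B]$ in which $\sigma$ is a parallelotope with edge vectors in $\Lambda$.

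Pairing opposite facets, we write each $[\sigma,B]$ as a sum of terms $(\sh_v-1)f$ with $v\in\Lambda$ and $f\in\cE$. Splitting each $v$ into steps $\pm v_i$, we obtain
\[p=\sum_{i=1}^n(\sh_{v_i}-1)f_i,\qquad f_i\in\cE.\]
By~\eqref{moment}, $A=\sum_iv_i\otimes\varphi_i$, where $\varphi_i$ is the resultant of $f_i$. The choice of basis forces $\varphi_i=0$ for $i\ge k$. By Lemma~\ref{resultant}, $f_i\in\cD$ for $i\ge k$.

\emph{Step 2.} For $x$ in the lattice generated by $v_k,\dots,v_n$, let $w(x):=e^{-\beta|x|}$ if $|x|\le R$, and $w(x):=0$ otherwise. Set $g_i:=\sum_xw(x)\sh_xf_i$ for $i<k$, and define $g$ by~\eqref{periodic}. Summation by parts gives
\[g=\sum_xw(x)\sh_xp-\sum_x\sum_{i\ge k}c_i(x)\sh_xf_i,\qquad c_i(x):=w(x-v_i)-w(x).\]

Consider first the pairs $(x,i)$ with $|x|\le R$ and $|x-v_i|\le R$. For these, $|c_i(x)|\le C\beta w(x)$ when $\beta\le1$. We fix $\beta>0$ so small that, for each $x$, the sum of the corresponding $c_i(x)f_i$ has seminorm less than $w(x)/2$. Subtracting these terms from $\frac12w(x)\sh_xp$ leaves an element of $\cP$.

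There are $O(R^n)$ other pairs with $c_i(x)\ne0$. For them $|x|\le R+C$ and $|c_i(x)|\le Ce^{-\beta R}$. By Lemma~\ref{growth}, their total contribution has seminorm at most $CR^{n+N}e^{-\beta R}$, which is less than $\frac14$ for $R$ large. The term $\frac12w(0)p=\frac12p$ is still available, so $g\in\frac14p+\cP$. In particular $g(\mathrm{id})>0$, and $g\ne0$.
\end{proof}

\subsection{Making the equilibrium stable}
To realize $g$ by an integrand, we need faces with distinct directions. To realize it by an open set of integrands, we need to correct small changes of stress by changing only the multiplicities.

We use the defect form of Rado's theorem~\cite[Section 11.2]{Oxley}. For a finite family $(W_\tau)_{\tau\in\Phi}$ of finite-dimensional subspaces of a vector space, the largest dimension spanned by a choice of vectors $w_\tau\in W_\tau$ is
\begin{equation}\label{rado}
\min_{\Psi\subseteq\Phi}\Big(\dim\sum_{\tau\in\Psi}W_\tau+\#(\Phi\setminus\Psi)\Big).
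\end{equation}
For a cell $\tau$, let $W_\tau:=\{[\tau,B]:B\in\cB(P_\tau)\}$, so that $\dim W_\tau\le d$.

\begin{proposition}\label{robust}
Every $g\in\cP\setminus\{0\}$ can be written as a finite sum $\sum_{\tau\in\Phi}[\tau,B_\tau]$, where $B_\tau\in K(P_\tau)$, the planes $P_\tau$ are pairwise distinct, and the vectors $[\tau,B_\tau]$ span $\sum_{\tau\in\Phi}W_\tau$.
\end{proposition}

\begin{proof}
Write $g$ as a sum of terms $[\sigma,B]$ with $\sigma$ an oriented simplex and $B=B_\omega(\sigma)\in K(P_\sigma)$. We treat each term separately and then take the union of the resulting families.

\emph{Step 1.} Choose $N$ points in the relative interior of $\sigma$ which, together with its vertices, are in general position in its plane. Let $\Phi$ be the family of all $k$-simplices spanned by these $N+k+1$ points, except $\sigma$, oriented like $\sigma$. Each $\tau\in\Phi$ belongs to a triangulation of $\sigma$ by members of $\Phi$: start from $\tau$ and add the missing vertices of $\sigma$ one at a time, coning off the visible facets. Averaging these triangulations, we find $c_\tau>0$ with $\partial\sigma=\sum_\tau c_\tau\partial\tau$ as simplicial chains.

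Now move the $N$ interior points slightly, to generic positions in $\R^n$. The simplicial identity persists, and~\eqref{stokes} gives
\begin{equation}\label{start}
[\sigma,B]=\sum_{\tau\in\Phi}[\tau,c_\tau B_\omega(\tau)],\qquad c_\tau B_\omega(\tau)\in K(P_\tau).
\end{equation}
Generically the planes $P_\tau$ are distinct, also across the different terms of $g$. Indeed, two simplices of $\Phi$ with a common vertex contain $k+2$ affinely independent points. In all other cases we can move a vertex of one simplex without moving the other.

\emph{Step 2.} Color the members of $\Phi$ independently and uniformly with $d+1$ colors. Fix $\tau\in\Phi$ and a color. For each of the $N$ movable points $s$ which is not a vertex of $\tau$, consider the $k+1$ simplices joining $s$ to the facets of $\tau$. The probability that for no $s$ they all have the given color is at most $(1-(d+1)^{-k-1})^{N-k-1}$.

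Since $\#\Phi\le(N+k+1)^{k+1}$, for $N$ large there is a coloring in which such an $s$ exists for every $\tau$ and every color. By~\eqref{stokes}, the spaces $W_\tau$ of any one color then span $W:=\sum_{\tau\in\Phi}W_\tau$.

\emph{Step 3.} Let $\Phi'$ be the union of the first $d$ color classes. If $\Psi\subseteq\Phi'$ omits $r$ members of $\Phi'$, it omits at most $r/d$ members of one of these classes. Hence $\dim\sum_{\tau\in\Psi}W_\tau\ge\dim W-r$. By~\eqref{rado}, there are $B'_\tau\in\cB(P_\tau)$, for $\tau\in\Phi'$, such that the vectors $[\tau,B'_\tau]$ span $W$. We choose $B'_\tau$ on the last color class so that $\sum_{\tau\in\Phi}[\tau,B'_\tau]=[\sigma,B]$.

Finally, let $B_\tau:=(1-t)c_\tau B_\omega(\tau)+tB'_\tau$. The sum of the $[\tau,B_\tau]$ is $[\sigma,B]$ for every $t$. They span $W$ for $t=1$, hence for all but finitely many $t$. By~\eqref{start}, $B_\tau\in K(P_\tau)$ for small $t$.
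\end{proof}

\section{Proof of Theorem~\ref{necessity}}
Let $\mathcal{O}$ be the interior of the set of integrands $G$ for which there is an identity
\begin{equation}\label{exact}
\sum_{\tau\in\Phi}\theta_\tau[\tau,T_G(P_\tau)]=\sum_{i<k}(\sh_{v_i}-1)g_i.
\end{equation}
Here $\Phi$ is a finite nonempty family of cells, $\theta_\tau>0$, the vectors $v_i$ are linearly independent, and $g_i\in\cE$. Taking moments and using~\eqref{moment}, we see that such a $G$ violates (AC1). Since $\mathcal{A}$ is open, it does not meet the closure of $\mathcal{O}$.

Conversely, let $F\notin\mathcal{A}$ and $\eps>0$. Take $g$ from Proposition~\ref{tube}, and write it as in Proposition~\ref{robust}. We have $B_\tau=\theta_\tau F(P_\tau)\Pi_\tau$ with $\theta_\tau>0$ and $|\Pi_\tau-\Pi_F(P_\tau)|<\eps$. Lemma~\ref{jets} gives an integrand $G_0$ with $\|G_0-F\|_{C^1}\le C(F)\eps$ and $B_\tau=\theta_\tau T_{G_0}(P_\tau)$. So~\eqref{exact} holds for $G_0$.

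The linear map
\[(\theta_\tau)_{\tau\in\Phi}\mapsto\sum_\tau\theta_\tau[\tau,T_G(P_\tau)]\]
takes values in the finite-dimensional space $\sum_\tau W_\tau$. It depends continuously on $G$ and is onto for $G=G_0$. For $G$ near $G_0$, it therefore attains the value $g$ at a nearby positive vector. Hence $G_0\in\mathcal{O}$. As $\eps$ is arbitrary, $F$ lies in the closure of $\mathcal{O}$.

Now let $G\in\mathcal{O}$. Translate the varifold $\sum_\tau\theta_\tau\tau$ by all the integer combinations of $v_1,\dots,v_{k-1}$ and add the results. The right-hand side of~\eqref{exact} telescopes to zero, which proves (i).

To prove (ii), let $0<\eta<\min\{1,\frac12\min_\tau\theta_\tau\}$. By Dirichlet's approximation theorem, there are positive integers $h$ and $n_\tau$ with $|h\theta_\tau-n_\tau|\le\eta$. Let $R:=\lceil h/\eta\rceil$, and let $V$ be the sum of the translates of $\sum_\tau n_\tau\tau$ by $\sum_{i<k}j_iv_i$, for $0\le j_i<R$. This is an integral polyhedral varifold. By~\eqref{exact},
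\[|V|(\R^n)\ge chR^{k-1},\qquad|\delta^GV|(\R^n)\le ChR^{k-2}+C\eta R^{k-1}\le ChR^{k-2},\]
with constants independent of $\eta$. Therefore
\[|\delta^GV|(\R^n)^k\le C\frac hR\,|V|(\R^n)^{k-1}\le C\eta\,|V|(\R^n)^{k-1}.\]
Since $\eta$ is arbitrarily small,~\eqref{ms} fails.\qed

\begin{remark}
The set $\mathcal{O}$ is nonempty for all $2\le k<n$, including surfaces in $\R^3$. Indeed, every $v\otimes\varphi$ with $\varphi(v)=0$ has the form $\Pi-\pi_P$ for a projection $\Pi$ onto some plane $P$, and finitely many of these matrices span the traceless ones. By Lemma~\ref{jets}, every matrix of trace $k$, in particular one of rank one, is an average of the stresses of some integrand.
\end{remark}

\section{Proof of Theorems~\ref{no.exponent} and~\ref{elliptic}}

\subsection{Proof of Theorem~\ref{no.exponent}}
\emph{Step 1.} We first build a network in the plane $\C$, with the Euclidean scalar product. Fix $m\in(2^{1/p},2)$ and let $\zeta:=e^{i\pi/4}$. The vertices of generation $j\ge0$ are the four points $z=2^{-j}\zeta^h$ with $h\equiv j$ modulo $2$. Two edges leave each such vertex:
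\[e=[z,z'],\qquad z':=\tfrac12\zeta^{\pm1}z,\qquad\text{carrying the force }\ \xi_e:=\pm i\,m^j\zeta^h(\zeta^{\pm1}-m).\]
A direct computation gives $\xi_e\cdot(z'-z)=(m/2)^j(1-m/2)/\sqrt2>0$. If $t_e$ is the unit vector along $z'-z$, then $\theta_e:=\xi_e\cdot t_e=c\,m^j$ for a constant $c>0$. Since $m<2$, the total mass $\sum_e\theta_e\hau^1(e)$ is finite.

The forces on the two edges leaving $z$ add up to $-\sqrt2\,m^j\zeta^h$. For $j\ge1$, so do the forces on the two edges arriving at $z$. Hence, for $X\in C^1$,
\begin{equation}\label{network}
\sum_e\xi_e\cdot(X(z')-X(z))=\sqrt2\sum_{z^4=1}z\cdot X(z).
\end{equation}
No term is left at the origin: the four forces at generation $j$ have zero sum, so they contribute $O((m/2)^j)$.

Let $\Pi_e(v):=(\xi_e\cdot v)\,t_e/\theta_e$, a projection onto $\R t_e$. The acute angle between $\zeta/2-1$ and the real axis lies strictly between $\pi/8$ and $\pi/4$. So edges with opposite signs $\pm$ are never parallel. Parallel edges with the same sign differ by a real homothety and have parallel forces. Thus $\Pi_e$ depends only on the direction of $e$, and there are finitely many directions.

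\emph{Step 2.} Write $\R^n=\C\times L\times\R^{n-k-1}$ with $L=\R^{k-1}$, and let $P_e:=\R t_e\oplus L$. Apply Lemma~\ref{jets} to the area, with a small $\rho$. We obtain a smooth integrand $F$ with $T_F(P_e)=\Pi_e\oplus\mathrm{id}_L\oplus0$.

Let $V$ be the sum of the cells $e\times[0,1]^{k-1}\times\{0\}$ with multiplicities $\theta_e/c\geq1$. By~\eqref{network} and the finiteness of the mass, $\delta^FV$ is a finite measure. We have $\theta\ge m^j$ on a set of $\hau^k$-measure at least $c'2^{-j}$. Since $m^p>2$, it follows that $\theta\notin L^{p,\infty}$.

\emph{Step 3.} It remains to check (AC1). By Lemma~\ref{jets}, all the stresses of $F$ lie within $O(\rho)$ of a compact set $\mathcal{K}$ independent of $\rho$. This set consists of the orthogonal projections of rank $k$ and of matrices which, in the splitting $L\oplus L^\perp$, have the form $\mathrm{id}_L\oplus B$ with $\tr B=1$. It suffices to show that the convex hull of $\mathcal{K}$ contains only matrices of rank at least $k$, and then to take $\rho$ small.

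An element of this convex hull has the form $A=S+(t\,\mathrm{id}_L\oplus B)$, where $S$ is a nonnegative combination of orthogonal projections of rank $k$ and $\tr B=t\ge0$. If $t=0$, then $A$ is an average of such projections and has rank at least $k$. If $t>0$, the $L$-block of $A$ is positive definite. Its Schur complement in $A$ is $B$ plus its Schur complement in the positive semidefinite matrix $S+(t\,\mathrm{id}_L\oplus0)$. This has trace at least $t$, so it is nonzero, and $\operatorname{rank}A\ge(k-1)+1$.\qed

\subsection{Proof of Theorem~\ref{elliptic}}
Write $\R^n=\C^3\times\R^{k-1}\times\R^{n-k-5}$, with coordinates $(z,y,x)$. For $(s,u)\in\R\times\R^{k-1}$, consider the rigid motion
\[g_{s,u}(z,y,x):=\big(e^{is}z_1,\ e^{i(s+u_1)}z_2,\ e^{-i(2s+u_1)}z_3,\ y+u,\ x\big).\]
Let $(c_1,c_2,c_3):=(1,1,-2)$ and $(\beta_1,\beta_2,\beta_3):=(\frac{11}2,\frac{11}2,4)$. For each cyclic permutation $(j,l,m)$ of $(1,2,3)$, define the complex $k$-form
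\[\gamma_j:=\Big(\frac{\beta_j+1}{ic_j}\,dz_j\wedge dy_1+\beta_j\,d\bar z_l\wedge d\bar z_m\Big)\wedge dy_2\wedge\dots\wedge dy_{k-1}.\]
Let $F$ be induced by the norm $\|\xi\|^2:=|\xi|^2+\sum_j|\gamma_j(\xi)|^2$ on $\Lambda_k\R^n$. The three rotation angles of $g_{s,u}$ add up to zero, so $g_{s,u}$ multiplies each $\gamma_j$ by a phase. Hence it preserves the energy.

For $w=(z,y,x)$, parametrize the orbit of $w$ by $\Phi_w(s,u):=g_{s,u}(w)$. Its energy density $\|\partial_s\Phi_w\wedge\partial_{u_1}\Phi_w\wedge\dots\wedge\partial_{u_{k-1}}\Phi_w\|$ does not depend on $(s,u)$, and its square is
\[E(z)=\sum_{(j,l,m)}\Big(c_j^2|z_j|^2+|z_lz_m|^2+\big|(\beta_j+1)z_j-\beta_j\bar z_l\bar z_m\big|^2\Big).\]
At $z=(1,1,1)$ the derivatives of $E$ in the imaginary directions vanish, since $E(\bar z)=E(z)$. The derivative in the $j$-th real direction is
\[2(c_j^2+2+\beta_j+1-\beta_l-\beta_m)=0.\]
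Thus $w_0:=((1,1,1),0,0)$ is a critical point of the energy density.

We deduce that its orbit $\Sigma$ is stationary; this is an instance of symmetric criticality~\cite{Palais}. Let $O=O_{s,u}$ be the linear part of $g_{s,u}$. By invariance, the derivative of the Lagrangian with respect to $\partial_\alpha\Phi$, evaluated along $\Phi_{w_0}$, is $Op_\alpha$ for a constant vector $p_\alpha$. For every $w\in\R^n$, the product $Op_\alpha\cdot Ow$ is constant. Differentiating the energy density at $w_0$ in the direction $w$, we get
\[0=\sum_\alpha Op_\alpha\cdot\partial_\alpha(Ow)=-\Big(\sum_\alpha\partial_\alpha(Op_\alpha)\Big)\cdot Ow.\]
Since $w$ is arbitrary, the Euler--Lagrange equation $\sum_\alpha\partial_\alpha(Op_\alpha)=0$ holds.

The map $\Phi_{w_0}$ embeds $(\R/2\pi\Z)\times\R^{k-1}$ properly, at distance $\sqrt3$ from the $y$-plane. The piece $\Sigma\cap\{|y|\le R\}$ has mass at least $cR^{k-1}$. Its first variation is carried by its boundary and is at most $CR^{k-2}$. Since $(k-1)^2>k(k-2)$, inequality~\eqref{ms} fails as $R\to\infty$.\qed

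\end{document}
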